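\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\newtheorem{defi}{Definition}[section]
\newtheorem{prop}[defi]{Proposition}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{cor}[defi]{Corollary}
\def\C{\mathbb C}
\def\D{\mathbb D}
\def\OO{\mathcal O}
\def\vi{\varphi}
\def\eps{\varepsilon}
\def\db{\bar\partial}
\def\rk{\operatorname{rk}}
\def\ord{\operatorname{ord}}
\def\tr{\operatorname{tr}}
\def\End{\operatorname{End}}
\def\fin{\hfill$\square$\medskip}
\newcommand{\pf}[1]{\noindent{\bf #1.}}

\begin{document}

\title{A Narasimhan--Seshadri theorem for Mahler equations and attracting basins}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

This article determines which linear Mahler systems $Y(z)=A(z)Y(z^p)$ can be transformed, by a holomorphic change of basis on the open complex unit disc, into a rational system whose matrix is unitary on the unit circle. The answer is a stability condition, and the unitary form of a stable system is unique. The singularity at $0$ may be arbitrary. We obtain this from a theorem of Narasimhan--Seshadri type which holds on the immediate basin of every attracting fixed point of every rational map of degree at least $2$.

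The theorem of Narasimhan and Seshadri \cite{NS,D1} has known counterparts for difference equations attached to an automorphism of a curve. Charbonneau and Hurtubise \cite{CH} treated the identity, and Mochizuki \cite{M1,M2,M3} treated the shift, the $q$-dilation and the translations of an elliptic curve. These authors suspend the automorphism and solve a monopole equation on the resulting $3$-manifold. This leaves out Mahler equations, because $z\mapsto z^p$ is not invertible. Their non-rational solutions have the unit circle as a natural boundary \cite{Rande,BCR}, and the description by connection matrices due to Poulet \cite{Poulet} is confined to regular singular systems.

The closest earlier results concern the $p$-adic disc. There, Kisin \cite{Kisin} and Genestier and Lafforgue \cite{GL} proved a criterion of the same kind, which yields the theorem ``weakly admissible implies admissible'' of Colmez and Fontaine \cite{CF}. Theorem \ref{thm-HP} below is its counterpart over $\C$. We have not found the complex statements in the literature, even as conjectures. Our arguments need an attracting fixed point, and they say nothing about parabolic basins or rotation domains.

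Let $o$ be an attracting or superattracting fixed point of a rational map of degree $\geq2$. Let $X$ be its immediate basin and $\vi:X\to X$ the restriction of the map. Then $\vi$ is proper, of some degree $p\geq2$, and $\vi^n\to o$ locally uniformly at a geometric rate \cite{Milnor}. The basic example is the unit disc $\D$ with $\vi(z)=z^p$, but $X$ may be infinitely connected. The words ``at infinity'' refer to points leaving every compact subset of $X$. Julia sets are uniformly perfect \cite{MR}, so $X$ is regular for the Dirichlet problem. We write $G_a$ for the Green function with pole $a$. It is positive, tends to $0$ at infinity, and equals $-\log|t|+O(1)$ in a local coordinate $t$ at $a$. We put $G=G_o$. Every holomorphic vector bundle on $X$ is trivial \cite[\S30]{Forster}.

\begin{defi}
A $\vi$-module is a holomorphic vector bundle $M$ on $X$ with a meromorphic map $\Phi:\vi^*M\to M$ which is holomorphic and invertible outside a finite set. The points where this fails are the singularities of $M$.

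A submodule is a subbundle $N$ such that $\Phi(z)N_{\vi(z)}=N_z$ at every non-singular point $z$.

A morphism $F:M\to M'$ is a meromorphic bundle map with finitely many poles such that $F\Phi=\Phi'\vi^*F$. An invertible morphism is called an isogeny.
\end{defi}

Choose a trivialization of $\det M$, so that $\det\Phi$ becomes a meromorphic function. The function
\begin{equation}\label{def-u}
u=\log|\det\Phi|+\sum_a\ord_a(\det\Phi)\,G_a
\end{equation}
is harmonic on $X$, and we set $\deg M=u(o)$. Another trivialization changes $u$ by $v-v\circ\vi$ with $v$ harmonic, so this real number is well defined. If $X=\D$, $o=0$ and $\Phi$ is given by a rational matrix $A$, Jensen's formula shows that $\deg M$ is the mean of $\log|\det A|$ on the unit circle.

\begin{defi}
A non-zero $\vi$-module $M$ is stable if $\deg N/\rk N<\deg M/\rk M$ for every submodule $N\neq0,M$. It is semistable if the non-strict inequalities hold.

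A Hermitian metric on $M$ is flat if it locally admits holomorphic orthonormal frames. It is canonical if it is flat and the operator norms of $\Phi(z)$ and $\Phi(z)^{-1}$ tend to $1$ at infinity.
\end{defi}

\begin{thm}\label{thm-main}
A $\vi$-module has a canonical metric if and only if it is isogenous to a direct sum of stable $\vi$-modules of degree $0$. On a stable $\vi$-module of degree $0$ the canonical metric is unique up to a positive constant.
\end{thm}

A square matrix of rational functions is called \emph{paraunitary} if its values on the unit circle are unitary.

\begin{thm}\label{thm-mahler}
Let $\vi$ be a finite Blaschke product of degree $\geq2$ fixing $0$, for instance $z^p$. Let $A$ be a meromorphic $r\times r$ matrix on $\D$ which is holomorphic and invertible outside a finite set. For $g\in GL_r(\OO(\D))$ put $A^g=g^{-1}A\,(g\circ\vi)$.

a) Some $A^g$ is paraunitary if and only if $(\OO^r,A)$ is isogenous to a direct sum of stable $\vi$-modules of degree $0$. If $(\OO^r,A)$ is stable, this paraunitary matrix is unique up to conjugation by $U(r)$.

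b) In every case, some $A^g$ is rational, has no singularity on the unit circle, and is block upper triangular with diagonal blocks that are positive multiples of paraunitary matrices.
\end{thm}

In rank one, Theorem \ref{thm-main} amounts to summing a telescoping series. In higher rank we iterate an operator $\beta$ on flat metrics. Three devices in this part of the proof are due, for lattices over $W(k)[[u]]$, to Genestier and Lafforgue \cite[\S\S2 and 4]{GL}: the iteration of a pull-back followed by a modification, the passage from a bounded orbit to an invariant lattice through a ``pseudo'' object, and the comparison of polygons with the parabola $i(r-i)$. The extraction of a destabilizing subbundle from rescaled metrics goes back to Uhlenbeck and Yau \cite{UY}. Besides classical function theory, we use Donaldson's solution of the Dirichlet problem for flat metrics \cite{D2}.

\medskip
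The article is organized as follows.

Section \ref{s-flat} collects the facts we need on flat metrics and degrees.

Section \ref{s-pseudo} introduces $\beta$ and shows that it has a fixed point as soon as it has a bounded orbit.

Section \ref{s-nec} proves the necessity of the condition in Theorem \ref{thm-main}, and the uniqueness.

Section \ref{s-suff} shows that stability makes the orbits bounded, which completes the proof of Theorem \ref{thm-main}. It follows that tensor products preserve semistability.

Section \ref{s-mahler} deduces Theorem \ref{thm-mahler}.

Section \ref{s-HP} expresses the result in terms of finite-dimensional linear algebra, for Mahler systems that are regular at $0$.

\medskip
We write $\Phi_n(z)=\Phi(z)\Phi(\vi z)\cdots\Phi(\vi^{n-1}z)$, which maps $M_{\vi^n z}$ to $M_z$. Preimages are counted with multiplicity. Metrics are added and compared as Hermitian forms. For subharmonic functions we refer to \cite{Ransford}.

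\section{Flat metrics and degrees}\label{s-flat}

The function $G_a\circ\vi-\sum_{\vi(y)=a}G_y$ is harmonic and tends to $0$ at infinity, so it vanishes. Iterating, evaluating at $o$ and using the symmetry of the Green function, we get
\begin{equation}\label{green-sum}
\sum_{\vi^n(y)=z}G(y)=G(z).
\end{equation}
By the maximum principle, $G_a/G$ lies between two positive constants outside any neighbourhood of $\{a,o\}$. Since $p\geq2$, the difference $G\circ\vi-G$ is a non-empty sum of Green functions. Hence, outside any neighbourhood of $o$, we have $G\circ\vi\geq\lambda G$ for some $\lambda>1$.

Let $S\subset X$ be a finite set containing the singularities and poles under consideration. Choose a regular value $\eps>0$ of $G$ so small that $\{G>\eps\}$ contains $S$ and the critical points of $\vi$. Put
$$X_0=\{G\geq\eps\},\qquad X_n=\vi^{-n}(X_0).$$
The $X_n$ are compact surfaces with smooth boundary $\partial X_n=\vi^{-n}(\partial X_0)$. Each lies in the interior of the next, and they exhaust $X$. The map $\vi^n:X\setminus X_n\to X\setminus X_0$ is an unramified covering. Summing a geometric series gives a constant $C$, independent of $n$, such that
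\begin{equation}\label{orbit-sum}
\sum_{j=0}^nG(\vi^jz)\leq C\,G(\vi^nz)\qquad\text{whenever }G(\vi^nz)\leq\eps.
\end{equation}

For two metrics $h,h'$ on a bundle $M$, put
$$\delta(h,h')(z)=\max_{0\neq v\in M_z}\Big|\log\frac{|v|_h}{|v|_{h'}}\Big|,\qquad d_n(h,h')=\max_{X_n}\delta(h,h').$$
We call $h$ and $h'$ \emph{asymptotic} if $\delta(h,h')$ tends to $0$ at infinity. A family of metrics is \emph{locally bounded} if its $\delta$-distance to a fixed metric is locally bounded. Two holomorphic orthonormal frames differ by a locally constant unitary matrix, so a flat metric has such a frame on any simply connected surface.

\begin{lem}\label{lem-flat}
a) If $F$ is a holomorphic map between bundles with flat metrics, $\log\|F\|$ is subharmonic. In particular, for flat $h,h'$, the function $\delta(h,h')$ is subharmonic, and an inequality $h\leq h'$ on the boundary of a compact set persists inside. Asymptotic flat metrics on the same bundle are equal.

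b) A sequence of flat metrics which is locally bounded outside a finite set has a subsequence converging locally uniformly, everywhere, to a flat metric.

c) Every smooth metric on $M|_{\partial X_n}$ extends to a unique continuous metric on $M|_{X_n}$ which is flat in the interior.
\end{lem}
\pf{Proof} Assertion a) is clear in orthonormal frames (see \cite{Lempert} for more general statements). For b), local boundedness at the exceptional points follows from a), by comparison with a fixed flat metric on a small disc. On a disc the metrics have the form $|v|_{h_j}=|g_jv|$, with $g_j$ and $g_j^{-1}$ holomorphic and locally bounded, and Montel's theorem applies. Assertion c) is the one-dimensional case of \cite[Theorem 1]{D2}; see also \cite{Wu}. \fin

\begin{lem}\label{lem-modif}
Let $M$ and $M'$ be bundles identified outside $S$ by a meromorphic map. Suppose that this map and its inverse have poles of order at most $m$, and put $\Gamma=m\sum_{a\in S}G_a$.

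a) If $h$ and $h'$ are flat metrics on $M$ and $M'$ over an open set, $\delta(h,h')-\Gamma$ extends to a subharmonic function across $S$.

b) For every flat metric $h'$ on $M'$ there is a unique flat metric $h$ on $M$ asymptotic to $h'$. It satisfies $\delta(h,h')\leq\Gamma$.
\end{lem}
\pf{Proof} The function in a) is subharmonic outside $S$ and bounded above near $S$, so its singularities are removable. For b), let $h^{(n)}$ be the flat metric on $M|_{X_n}$ equal to $h'$ on $\partial X_n$. By a) we have $\delta(h^{(n)},h')\leq\Gamma$ on $X_n\setminus S$. Lemma \ref{lem-flat} b) and a diagonal argument give a flat limit $h$ with the same bound. Uniqueness follows from Lemma \ref{lem-flat} a). \fin

Let $M$ be a $\vi$-module. We apply this lemma to $\Phi:\vi^*M\to M$ and keep the notation $\Gamma$. By \eqref{orbit-sum} there is a constant $C_0$ such that
\begin{equation}\label{C0}
\sum_{j=0}^{n-1}\Gamma(\vi^jz)\leq C_0\qquad\text{whenever }G(\vi^nz)\leq\eps.
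\end{equation}
For a metric $h$ on $M$, let $Th$ be the image of $\vi^*h$ under $\Phi$. Thus $|v|_{Th}=|\Phi(z)^{-1}v|_h$ for $v\in M_z$ and $z\notin S$, and
$$\delta(Th,h)=\max\big(\log\|\Phi\|,\log\|\Phi^{-1}\|\big).$$
By Lemma \ref{lem-modif}, a flat metric $h$ is canonical if and only if $\delta(Th,h)\leq\Gamma$. The same lemma, applied to an isogeny, shows that the existence of a canonical metric depends only on the isogeny class of $M$. Canonical metrics pass to direct sums, duals, tensor products and exterior powers.

\begin{lem}\label{lem-rank1}
Let $L$ be a $\vi$-module of rank one.

a) There is a flat metric on $L$, which we call normalized, for which
$$\log\|\Phi\|=\deg L-\sum_a\ord_a(\Phi)\,G_a.$$
There is a canonical metric on $L$ if and only if $\deg L=0$.

b) Let $M$ be a $\vi$-module with a flat metric which is canonical for $(M,e^{-\mu}\Phi_M)$, where $\mu\in\mathbb R$. If $F:L\to M$ is a non-zero morphism, then $\deg L\leq\mu$. If equality holds and $F$ is holomorphic, then $\|F\|$ is bounded, $L$ being given its normalized metric.
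\end{lem}
\pf{Proof} a) Trivialize $L$ and let $u$ be as in \eqref{def-u}. The flat metrics are those giving the basis vector the length $e^v$, with $v$ harmonic. For such a metric,
$$\log\|\Phi\|+\sum_a\ord_a(\Phi)\,G_a=u+v-v\circ\vi.$$
The series $v=-\sum_{n\geq0}(u\circ\vi^n-u(o))$ converges locally uniformly and makes the right side equal to $u(o)$. If a flat metric is canonical, the right side is harmonic and tends to $0$ at infinity. It then vanishes, and so does its value $u(o)$ at $o$.

b) Include the poles of $F$ in $S$. We have $F(z)=\Phi_{M,n}(z)F(\vi^nz)\Phi_{L,n}(z)^{-1}$. By \eqref{orbit-sum} and \eqref{C0},
$$\log\|F\|\leq n(\mu-\deg L)+C\quad\text{on }\partial X_n,$$
with $C$ independent of $n$. Let $m'\geq0$ bound the orders of the poles of $F$. The subharmonic function $\log\|F\|-m'\sum_{a\in S}G_a$ obeys the same bound on all of $X_n$, and it is not identically $-\infty$. Letting $n\to\infty$ gives both assertions. \fin

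The degree is additive in exact sequences. If a morphism $M\to M'$ is generically an isomorphism, Lemma \ref{lem-rank1} b) applied to its determinant gives
\begin{equation}\label{deg-ineq}
\deg M\leq\deg M'.
\end{equation}
In particular, isogenies preserve the degree. A meromorphic map from $X$ to a Grassmannian is holomorphic. Hence the generic kernel and the generic image of a morphism extend to submodules, which we call its kernel and its image.

\begin{lem}\label{lem-schur}
Every endomorphism $F$ of a stable $\vi$-module $M$ of degree $0$ is a scalar.
\end{lem}
\pf{Proof} The coefficients of the characteristic polynomial of $F$ are $\vi$-invariant meromorphic functions. They are constant because $\vi^n\to o$. After subtracting a scalar, we may assume that the kernel $K$ of $F$ is non-zero. If $F\neq0$, both $K$ and the image $I$ are proper and non-zero. Then $\deg I<0<\deg(M/K)$, contradicting \eqref{deg-ineq}. \fin

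\section{Pseudo-canonical metrics}\label{s-pseudo}

\begin{defi}
Let $h$ be a flat metric on a $\vi$-module $M$. We denote by $\beta h$ the unique flat metric on $M$ asymptotic to $Th$. We call $h$ pseudo-canonical if $\delta(\beta^kh,h)(z)$ is bounded independently of $k\geq0$ and $z\in X$.
\end{defi}

We have $\delta(\beta h,Th)\leq\Gamma$, and the canonical metrics are the fixed points of $\beta$. Since $\delta(Th,Th')=\delta(h,h')\circ\vi$, induction and \eqref{C0} give
\begin{equation}\label{beta-T}
\delta(\beta^nh,T^nh)\leq C_0\quad\text{on }\partial X_n.
\end{equation}
The maximum principle then yields, for all flat $h,h'$ and all $n$,
\begin{equation}\label{spread}
d_n(\beta^nh,\beta^nh')\leq d_0(h,h')+2C_0.
\end{equation}
The operator $\beta$ is continuous for locally uniform convergence. Indeed, if $h^{(j)}\to h$, the metrics $\beta h^{(j)}$ are locally bounded outside $S$, so Lemma \ref{lem-flat} b) applies. Every limit point is flat and lies within $\Gamma$ of $Th$, hence equals $\beta h$.

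\begin{prop}\label{prop-bounded}
The following conditions on $M$ are equivalent.

i) There is a flat metric $h$ such that $d_0(\beta^nh,h)$ is bounded.

ii) There is a pseudo-canonical metric.

iii) There is a canonical metric.
\end{prop}
\pf{Proof} Clearly iii) implies i).

Assume i), and put $h_n=\beta^nh$. By \eqref{spread} there is $C$ such that $d_n(h_{n+k},h_n)\leq C$ for all $n$ and $k$. In particular $(h_n)$ is locally bounded, and a subsequence $h_{n_j}$ converges to a flat metric $h_\infty$. For each $k$ we have $h_{n_j+k}\to\beta^kh_\infty$. Therefore $\delta(\beta^kh_\infty,h_\infty)\leq C$ on $X$, which proves ii).

Now let $h$ be pseudo-canonical, and put $h_k=\beta^kh$. There is $c\geq1$ such that $c^{-1}h\leq h_k\leq ch$ for all $k$. Consider the averages
$$a_N=\frac1N\sum_{k=0}^{N-1}h_k,\qquad a_N'=\frac1N\sum_{k=1}^{N}h_k.$$
Their difference is $(h_N-h_0)/N$, so $\delta(a_N,a'_N)\leq\eta_N$ on $X$ for constants $\eta_N\to0$. As $T$ is linear on Hermitian forms, $\delta(Ta_N,a_N')\leq\Gamma$. Hence
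\begin{equation}\label{almost}
\delta(Ta_N,a_N)\leq\Gamma+\eta_N.
\end{equation}

The metric $a_N$ need not be flat. Let $b_{N,n}$ be the flat metric on $M|_{X_n}$ equal to $a_N$ on $\partial X_n$. It lies between $c^{-1}h$ and $ch$. The diagonal map
$$(M,b_{N,n})\longrightarrow\Big(M^{\oplus N},\ \tfrac1N(h_0\oplus\dots\oplus h_{N-1})\Big)$$
goes between flat bundles and has norm $1$ on $\partial X_n$. Thus $a_N\leq b_{N,n}$ on $X_n$. Using this for $n+1$ gives $b_{N,n}\leq b_{N,n+1}$ on $\partial X_n$, hence on $X_n$. So $b_{N,n}$ increases with $n$ to a flat metric $b_N$ on $X$, with $c^{-1}h\leq b_N\leq ch$.

On $\partial X_{n+1}$, inequality \eqref{almost} reads $\delta(Tb_{N,n},b_{N,n+1})\leq\Gamma+\eta_N$. By Lemma \ref{lem-modif} a) this holds on $X_{n+1}\setminus S$. In the limit, $\delta(Tb_N,b_N)\leq\Gamma+\eta_N$. A subsequence of $(b_N)$ converges to a flat metric $b$ with $\delta(Tb,b)\leq\Gamma$, and $b$ is canonical. \fin

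\section{Splitting and uniqueness}\label{s-nec}

\begin{prop}\label{prop-nec}
Let $M\neq0$ have a canonical metric. Then $M$ is semistable of degree $0$, and every submodule of degree $0$ is the image of an idempotent endomorphism. Consequently $M$ is isogenous to a direct sum of stable submodules of degree $0$.
\end{prop}

\begin{prop}\label{prop-unique}
If $h$ and $h'$ are canonical metrics on $M$, there is an isogeny $F:M\to M$ such that $F^*h$ is asymptotic to $h'$.
\end{prop}

Both statements will follow from the next one, which replaces a smooth and nearly invariant section by a meromorphic invariant one. We regard $|\db s|^2$ as an area form; it does not depend on a metric on $X$.

\begin{prop}\label{prop-rigid}
Let $M$ have a canonical metric. Let $s$ be a bounded smooth section of $M$ such that
$$|\Phi(z)s(\vi z)-s(z)|=O(G(z))\ \text{ at infinity},\qquad\int_XG\,|\db s|^2<\infty.$$
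Then there is a meromorphic section $s'$ with finitely many poles such that $\Phi\vi^*s'=s'$ and $|s'-s|\to0$ at infinity.
\end{prop}

\begin{lem}\label{lem-vanish}
Let $U$ be a component of $\{G<\eps'\}$, where $\eps'>0$, and let $q:\widetilde U\to U$ be a covering. Let $E$ be a bundle on $X$ with a flat metric, and $t$ a holomorphic section of $q^*E$. Suppose that $|t|\leq\omega\circ q$, where $\omega$ is bounded on $U$ and tends to $0$ at the infinity of $X$. Then $t=0$.

In particular, a meromorphic section of $E$ which has finitely many poles and tends to $0$ at infinity is zero.
\end{lem}
\pf{Proof} Put $\psi(z)=\sup_{q(x)=z}\log|t(x)|$. Over a disc in $U$ the branches of $t$ form a bounded, hence equicontinuous, family of holomorphic sections. So $e^\psi$ is continuous, and $\psi$ is subharmonic or identically $-\infty$. Let $A$ be an upper bound for $\psi$, and let $R>0$. The upper limit of $\psi+R(\eps'-G)$ is at most $A$ at boundary points of $U$ in $X$, and is $-\infty$ at the infinity of $X$. Thus $\psi\leq A-R(\eps'-G)$ on $U$, and we let $R\to\infty$. The last assertion follows by taking $\eps'$ small and using analytic continuation. \fin

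We shall also use the following consequence of the Riesz decomposition: if $w$ is smooth, subharmonic and bounded above on $X$, then
\begin{equation}\label{riesz}
\int_XG\,\Delta w<\infty.
\end{equation}
We give $\End M$ the Hilbert--Schmidt metric, which is canonical when the metric of $M$ is.

\medskip
\pf{Proof of Proposition \ref{prop-nec}, assuming Proposition \ref{prop-rigid}} Lemma \ref{lem-rank1} a) gives $\deg M=0$. Let $N$ be a submodule of rank $i$. Lemma \ref{lem-rank1} b), applied to the inclusion $\iota:\det N\to\Lambda^iM$, gives $\deg N\leq0$.

Suppose that $\deg N=0$. The same lemma shows that the smooth subharmonic function $w=\log\|\iota\|$ is bounded above. Let $\pi$ be the orthogonal projection onto $N$. In a local holomorphic orthonormal frame, let $Z$ be a holomorphic matrix whose columns are a basis of $N$. Then $\pi=Z(Z^*Z)^{-1}Z^*$, and $2w-\log\det(Z^*Z)$ is harmonic. Differentiation gives
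$$\partial_z\partial_{\bar z}\log\det(Z^*Z)=\tr\big((Z^*Z)^{-1}(\partial_zZ)^*(1-\pi)\partial_zZ\big)=|\partial_{\bar z}\pi|^2.$$
By \eqref{riesz}, $\int G|\db\pi|^2$ is finite. Moreover $\Phi(z)\pi(\vi z)\Phi(z)^{-1}$ is the $Th$-orthogonal projection onto $N_z$, where $h$ is the given metric. Since $\delta(Th,h)\leq\Gamma$, it differs from $\pi(z)$ by $O(G(z))$.

Proposition \ref{prop-rigid} provides an endomorphism $\pi'$ of $M$ with $\pi'-\pi\to0$ at infinity. The sections $\pi'^2-\pi'$ and $(\Lambda^i\pi'-1)\iota$ tend to $0$ at infinity, the second because $\iota$ is bounded. Both vanish by Lemma \ref{lem-vanish}. Thus $\pi'$ is idempotent, its rank is $\lim\tr\pi'=i$, and $\Lambda^i\pi'$ fixes $\det N$. Its image is therefore $N$.

Let $N'$ be the kernel of $\pi'$. The map $N\oplus N'\to M$ is an isogeny with inverse $(\pi',1-\pi')$, so $\deg N'=0$. If $N\neq0,M$, both $N$ and $N'$ are semistable of degree $0$. Restricting idempotents of $M$ shows that their submodules of degree $0$ are again images of idempotents. The last assertion follows by induction on the rank. \fin

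\pf{Proof of Proposition \ref{prop-unique}, assuming Proposition \ref{prop-rigid}} By \eqref{spread}, $\delta(h,h')$ is bounded on $X$. Define $s$ by $h'(v,w)=h(sv,w)$. Then $s$ and $s^{-1}$ are bounded. In a local holomorphic $h$-orthonormal frame, $s=g^*g$ with $g$ holomorphic, and
$$\partial_{\bar z}s=(\partial_zg)^*g,\qquad\partial_z\partial_{\bar z}\tr s=|\partial_zg|^2.$$
Applying \eqref{riesz} to $\tr s$ shows that $\int G|\db s|^2$ is finite. The endomorphism $\Phi\,\vi^*s\,\Phi^{-1}$ compares $Th'$ with $Th$, so it differs from $s$ by $O(G)$. We obtain an endomorphism $s'$ of the $\vi$-module $M$ with $s'-s\to0$ at infinity.

The characteristic polynomial of $s'$ is constant, as in Lemma \ref{lem-schur}. Its roots are the limits of the eigenvalues of $s$, hence positive. Choose a real polynomial $Q$ with $Q(c)=\sqrt c$ at each root $c$, and put $F=Q(s')$. Since $\det F$ is a non-zero constant, $F$ is an isogeny. At infinity $F-Q(s)\to0$, and $Q(s)-s^{1/2}\to0$ because $s$ is self-adjoint. As $|s^{1/2}v|_h=|v|_{h'}$, the metrics $F^*h$ and $h'$ are asymptotic. \fin

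\pf{Beginning of the proof of Proposition \ref{prop-rigid}} We first construct $s'$ on $X\setminus X_0$. Let $z\notin X_0$ and $\vi^n(y)=z$. By \eqref{C0}, $\|\Phi_j(y)^{\pm1}\|\leq e^{C_0}$ for $j\leq n$. The identity
$$s(y)-\Phi_n(y)s(z)=\sum_{j=0}^{n-1}\Phi_j(y)\big(s(\vi^jy)-\Phi(\vi^jy)s(\vi^{j+1}y)\big)$$
and \eqref{orbit-sum} give a constant $C_1$, independent of $n$ and $y$, such that
\begin{equation}\label{branch}
|\Phi_n(y)^{-1}s(y)-s(z)|\leq C_1G(z).
\end{equation}

Let $U$ be a component of $X\setminus X_0$, with universal covering $q:\widetilde U\to U$ and base point $x_0$. Let $\Sigma_n$ be the set of the $p^n$ holomorphic maps $\sigma:\widetilde U\to X\setminus X_n$ such that $\vi^n\sigma=q$. For $\sigma\in\Sigma_n$ define a section of $q^*M$ by
$$s_\sigma(x)=\Phi_n(\sigma x)^{-1}s(\sigma x).$$
Fix a compact set $K\subset\widetilde U$. Harnack's inequality gives $G(\sigma x_0)\leq c_KG(\sigma x)$ for $x\in K$, with $c_K$ independent of $\sigma$ and $n$. The fibres of $q|_K$ have at most $m_K$ elements, for some $m_K$, and a map $\sigma\in\Sigma_n$ is determined by one of its values. So each point of $X\setminus X_n$ equals $\sigma(x)$ for at most $m_K$ pairs $(\sigma,x)\in\Sigma_n\times K$. As $\Phi_n\circ\sigma$ is holomorphic, we obtain
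$$\sum_{\sigma\in\Sigma_n}G(\sigma x_0)\int_K|\db s_\sigma|^2\leq c_Km_Ke^{2C_0}\int_{X\setminus X_n}G\,|\db s|^2.$$
The right side tends to $0$ as $n\to\infty$. By \eqref{green-sum} the weights $G(\sigma x_0)$ have the fixed positive sum $G(qx_0)$. Hence $\min_{\sigma\in\Sigma_n}\int_K|\db s_\sigma|^2\to0$.

Letting $K$ exhaust $\widetilde U$, we find a uniformly bounded sequence of sections $s_\sigma$ whose $\db$ tends to $0$ in $L^2_{\rm loc}$. A weak limit point $s'$ is holomorphic, by Weyl's lemma. By \eqref{branch} it satisfies $|s'-q^*s|\leq C_1G\circ q$. For any deck transformation $\gamma$, Lemma \ref{lem-vanish} applies to $\gamma^*s'-s'$, so $s'$ descends to $U$. Doing this for every $U$ gives a holomorphic section $s'$ on $X\setminus X_0$ with $|s'-s|\leq C_1G$.

The holomorphic section $\Phi\vi^*s'-s'$ on $X\setminus X_1$ tends to $0$ at infinity. By Lemma \ref{lem-vanish} it vanishes on $\{G<\eps'\}$ for small $\eps'$. The minimum principle for $G\circ\vi$ shows that no component of $X\setminus X_1$ is relatively compact in $X$, so each of them meets this set. Therefore
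\begin{equation}\label{funct}
\vi^*s'=\Phi^{-1}s'
\end{equation}
on $X\setminus X_1$.

\medskip
\pf{End of the proof of Proposition \ref{prop-rigid}} It remains to extend $s'$ meromorphically to $X$. Its poles will then be finite in number, since they lie in $X_0$.

Let $W\subset X_0$ be a small closed disc centred at $o$, and choose $n$ with $\vi^n(X_0)\subset W$. The trace
$$z\longmapsto p^{-n}\sum_{\vi^n(y)=z}\Phi_n(y)^{-1}s'(y)$$
is a meromorphic section on the connected set $X\setminus W$. By \eqref{funct} it equals $s'$ outside $X_0$. Shrinking $W$, we extend $s'$ meromorphically to $X\setminus\{o\}$, and \eqref{funct} persists by analytic continuation. If $o$ has a preimage $y\neq o$, then \eqref{funct} near $y$ shows that $s'$ is meromorphic at $o$.

Suppose finally that $\vi^{-1}(o)=\{o\}$. Then $G\circ\vi=pG$, and $\vi(t)=t^p$ in a B\"ottcher coordinate $t$ at $o$. We claim that $s'$ has no pole at points $z\neq o$ close to $o$. Choose $j$ with $p^j>\#S$. If $z$ is close enough to $o$, it has $p^j$ distinct preimages under $\vi^j$, and none of its preimages of order $\leq j$ lies in $S$. Continue these $p^j$ backward orbits indefinitely. Beyond step $j$ they are pairwise disjoint, because the value of $G$ determines the step. So one of them, say $(y_n)$, avoids $S$. For large $n$ we have $y_n\notin X_0$, and $(\vi^n)^*s'=\Phi_n^{-1}s'$ is holomorphic at $y_n$. This proves the claim.

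In a local frame at $o$, we may now choose a small $\rho<1$ and a large $k$ such that
$$\|\Phi(t)^{-1}\|\leq|t|^{-k}\ \text{ for }0<|t|\leq\rho,\qquad|s'(t)|\leq|t|^{-k}\ \text{ for }\rho^p\leq|t|\leq\rho.$$
By \eqref{funct}, the second bound at $t$ implies $|s'(t^p)|\leq|t|^{-2k}\leq|t^p|^{-k}$. It thus holds for all $0<|t|\leq\rho$, and $s'$ is meromorphic at $o$. \fin

\section{Stability implies the existence of a canonical metric}\label{s-suff}

We state the remaining proposition, deduce the main theorem from it, and then prove it.

\begin{prop}\label{prop-stable}
Let $M$ be stable of degree $0$. There is a flat metric $h_0$ on $M$ such that $d_0(\beta^nh_0,h_0)$ is bounded.
\end{prop}

\pf{Proof of Theorem \ref{thm-main}, assuming Proposition \ref{prop-stable}} By Propositions \ref{prop-stable} and \ref{prop-bounded}, a stable $\vi$-module of degree $0$ has a canonical metric. This property passes to direct sums and is invariant under isogeny. The converse is Proposition \ref{prop-nec}. If $M$ is stable, the isogeny of Proposition \ref{prop-unique} is a scalar by Lemma \ref{lem-schur}. Then $h'$ is asymptotic to a constant multiple of $h$, hence equal to it. \fin

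\pf{Beginning of the proof of Proposition \ref{prop-stable}} Let $r=\rk M$. By Lemma \ref{lem-rank1} we may assume $r\geq2$. A trivialization of $M$ gives a flat metric. Multiplying it by the exponential of a harmonic function, we obtain a flat metric $h_0$ whose determinant is canonical. Put $h_n=\beta^nh_0$. The uniqueness in Lemma \ref{lem-modif} shows that $\beta$ commutes with determinants, so $\det h_n=\det h_0$.

For $0\leq i\leq r$ define
$$\ell_n^i(z)=\log\max\{|v|_{h_0}:v\in\Lambda^iM_z,\ |v|_{h_n}\leq1\},\qquad P_n(i)=\max_{X_0}\ell_n^i.$$
The functions $\ell_n^i$ are subharmonic. We have $P_n(0)=P_n(r)=0$ and
$$d_0(h_n,h_0)=\max\big(P_n(1),P_n(r-1)\big).$$
It is therefore enough to bound the numbers $P_n(i)$ from above.

\begin{lem}\label{lem-local}
a) For fixed $j$ and $k$, the sequence $d_j(h_{n+k},h_n)$ is bounded.

b) For each $j$ there is $c_j$ such that $\ell_n^i\leq P_n(i)+c_j$ on $X_j$, for all $n$ and $i$.
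\end{lem}
\pf{Proof} For $n\geq j$, inequality \eqref{spread} gives $d_j(h_{n+k},h_n)\leq d_0(h_k,h_0)+2C_0$, which proves a). By a) and \eqref{beta-T}, $\delta(h_n,T^jh_n)$ is bounded on $\partial X_j$ independently of $n\geq0$. Using this for $h_n$ and for $h_0$, we get $\ell_n^i(z)\leq\ell_n^i(\vi^jz)+c_j\leq P_n(i)+c_j$ for $z\in\partial X_j$. The maximum principle gives b). \fin

The next lemma is a first-exit version of the polygon argument of \cite[\S4]{GL}.

\begin{lem}\label{lem-exit}
Suppose that the numbers $P_n(i)$ are not bounded above. Then there are $i\in\{1,\dots,r-1\}$ and a sequence of integers $n\to\infty$ along which
\begin{gather}
P_m(i)\leq P_n(i)\quad\text{for all }m\leq n,\label{record}\\
2P_n(i)-P_n(i-1)-P_n(i+1)\longrightarrow+\infty.\label{gap}
\end{gather}
\end{lem}
\pf{Proof} For an integer $R\geq1$ put $Q_R(i)=R\,i(r-i)$. Let $n$ be the first index for which $P_n-Q_R$ takes a positive value, and let $i$ maximize $P_n-Q_R$. Then $0<i<r$, and $P_m(i)\leq Q_R(i)<P_n(i)$ for $m<n$. By maximality, the expression in \eqref{gap} is at least $2Q_R(i)-Q_R(i-1)-Q_R(i+1)=2R$. Let $R\to\infty$ along a subsequence on which $i$ is constant. \fin

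\pf{End of the proof of Proposition \ref{prop-stable}} Suppose that the $P_n(i)$ are not bounded above, and take $i$ and the sequence of Lemma \ref{lem-exit}. We shall construct a submodule $N$ of rank $i$ with $\deg N\geq0$.

On the universal covering $\widetilde X$ choose a holomorphic orthonormal frame for each $h_n$. Let $g_n:\widetilde X\to GL_r(\C)$ express the frame of $h_n$ in that of $h_0$, and put
$$Y_n=e^{-P_n(i)}\Lambda^ig_n.$$
At a point above $z$, the norm of $Y_n$ is $\exp(\ell_n^i(z)-P_n(i))$. By Lemma \ref{lem-local} b) we may pass to a subsequence along which $Y_n$ converges locally uniformly to a holomorphic matrix $Y$. All limits below are taken along this subsequence. The function $\|Y\|$ descends to $X$, and its maximum on $X_0$ is $1$. In particular $Y\neq0$.

If $s_1\geq\dots\geq s_r$ are the singular values of $g_n(x)$, the two largest singular values of $\Lambda^ig_n(x)$ are $s_1\cdots s_i$ and $s_1\cdots s_{i-1}s_{i+1}$. Above $X_0$ we therefore have
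$$\|\Lambda^2Y_n\|=e^{-2P_n(i)}\|\Lambda^{i-1}g_n\|\,\|\Lambda^{i+1}g_n\|\leq e^{P_n(i-1)+P_n(i+1)-2P_n(i)}.$$
By \eqref{gap} and analytic continuation, $\Lambda^2Y=0$. So $Y$ has rank one outside a discrete set. Each $Y_n(x)$ attains its norm at a decomposable unit vector, whose image is decomposable. Hence, when $Y(x)\neq0$, its image is spanned by a decomposable vector.

Let $x$ lie above $z$. As a subspace of $\Lambda^iM_z$, the image of $Y(x)$ is
$$L_z=\big\{\lim e^{-P_n(i)}v_n\ :\ v_n\in\Lambda^iM_z,\ \sup_n|v_n|_{h_n}<\infty\big\},$$
where only convergent sequences are considered. This depends only on $z$. Thus $Y$ defines a subbundle $N\subset M$ of rank $i$, with $\det N_z=L_z$ outside a discrete set. For $z\notin S$, the sequence
$$\delta(Th_n,h_n)(z)\leq\Gamma(z)+\delta(h_{n+1},h_n)(z)$$
is bounded, by Lemma \ref{lem-local} a). It follows that $\Lambda^i\Phi(z)L_{\vi(z)}=L_z$. So $N$ is a submodule.

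Let $\kappa$ be the normalized metric on $\det N$, and let $y$ be the norm of $Y$ as a map from $\Lambda^i\C^r$ to $(\det N,\kappa)$. The function $y$ descends to $X$, is not identically zero on $X_0$, and has subharmonic logarithm.

Fix $k\geq1$, a point $x$ above $z\in\partial X_k$, and a unit vector $e\in\Lambda^i\C^r$. The vector $v_n=\Lambda^ig_n(x)e$ has length $1$ for $h_n$. By \eqref{beta-T} applied to $h_{n-k}$, the vector $v_n'=\Lambda^i\Phi_k(z)^{-1}v_n$ has length at most $e^{iC_0}$ for $h_{n-k}$. It lies above $\vi^kz\in\partial X_0$, so \eqref{record} gives
$$|v'_n|_{h_0}\leq e^{iC_0+P_{n-k}(i)}\leq e^{iC_0+P_n(i)}.$$
Divide by $e^{P_n(i)}$ and pass to the limit. We find that $v'=\Lambda^i\Phi_k(z)^{-1}Y(x)e$, which belongs to $\det N_{\vi^kz}$, satisfies $|v'|_{h_0}\leq e^{iC_0}$.

On the compact set $\partial X_0$, the metrics $\kappa$ and $h_0$ on $\det N$ are comparable. By Lemma \ref{lem-rank1} a) and \eqref{orbit-sum}, the norm of $\Phi_k(z)$ on $(\det N,\kappa)$ is at most a constant times $e^{k\deg N}$. Hence
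$$y\leq Ce^{k\deg N}\quad\text{on }\partial X_k,$$
with $C$ independent of $k$. The same bound holds on $X_0$ by the maximum principle. Letting $k\to\infty$ gives $\deg N\geq0$, which contradicts stability. \fin

\begin{cor}
The tensor product of two semistable $\vi$-modules is semistable.
\end{cor}
\pf{Proof} After multiplying the maps $\Phi$ by positive constants, both degrees are $0$. A non-zero submodule of degree $0$ and minimal rank is stable, and the quotient is zero or semistable of degree $0$. So each factor is a successive extension of stable modules of degree $0$. By Theorem \ref{thm-main}, the tensor product is a successive extension of modules with canonical metrics, which are semistable of degree $0$. Finally, let $0\to M'\to M\to M''\to0$ be an extension of semistable modules of degree $0$, and $N\subset M$ a submodule. By \eqref{deg-ineq}, $\deg N$ is at most the sum of the degrees of the kernel and the image of $N\to M''$, and both are $\leq0$. \fin

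\section{Normal forms on the disc}\label{s-mahler}

Here $X=\D$ and $\vi$ is as in Theorem \ref{thm-mahler}. The following lemma is a case of the Blaschke--Potapov factorization \cite{Potapov}.

\begin{lem}\label{lem-potapov}
Let $B$ be a meromorphic matrix on $\D$, holomorphic and invertible outside a finite set. Then $\|B^{\pm1}\|\to1$ at the boundary if and only if $B$ is paraunitary.
\end{lem}
\pf{Proof} Only one implication needs proof. After multiplying by a finite Blaschke product, we may assume $B$ holomorphic. If $\det B(a)=0$, let $\pi$ be the orthogonal projection onto a line orthogonal to the image of $B(a)$. Multiplying $B$ on the left by the paraunitary matrix $1-\pi+\frac{1-\bar az}{z-a}\pi$ keeps it holomorphic and removes one zero of its determinant. After finitely many steps, $B$ and $B^{-1}$ are holomorphic. Their norms are then at most $1$, so $B$ is everywhere unitary, hence constant. \fin

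\pf{Proof of Theorem \ref{thm-mahler}} Every flat metric on $\OO^r$ has a global orthonormal frame $g\in GL_r(\OO(\D))$, unique up to right multiplication by $U(r)$. The matrix of $\Phi$ in this frame is $A^g$. By Lemma \ref{lem-potapov}, the metric is canonical exactly when $A^g$ is paraunitary. So a) follows from Theorem \ref{thm-main}.

We prove b) by induction on $r$. Let $M'$ be a maximal proper submodule of $M=(\OO^r,A)$. The quotient has no non-trivial submodule, so it is stable. By a), in a suitable frame its matrix $A''$ is a positive multiple of a paraunitary matrix. If $M'=0$ we are done. Otherwise $M'$ has, by induction, a matrix $A'$ of the required form. Extensions of vector bundles on $\D$ split, so we may assume
$$A=\begin{pmatrix}A'&H\\0&A''\end{pmatrix}.$$
The change of basis $\left(\begin{smallmatrix}1&Z\\0&1\end{smallmatrix}\right)$ replaces $H$ by $H+A'(Z\circ\vi)-ZA''$.

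Let $b$ be a polynomial, vanishing only at singularities of $A$, such that $bA$ is holomorphic on $\D$. Choose $\rho<1$ such that these singularities lie in $\{|z|<\rho\}$. Let $E$ be the Banach space of matrices of the size of $H$ that are continuous on $\{|z|\leq\rho\}$ and holomorphic inside. The operator $Z\mapsto Z\,bA''$ on $E$ is injective. Its image contains $\det(bA'')E$, which has finite codimension, so it is Fredholm. The operator $Z\mapsto Z\circ\vi$ is compact, by the Schwarz lemma and Montel's theorem. Therefore
$$\Theta(Z)=Z\,bA''-bA'(Z\circ\vi)$$
has closed image of finite codimension. Polynomials are dense in $E$, so $bH=\Theta(Z)+R$ with $Z\in E$ and $R$ polynomial. The resulting formula
$$Z=\big(H-R/b+A'(Z\circ\vi)\big)A''^{-1}$$
extends $Z$ holomorphically to the successive preimages of $\{|z|<\rho\}$, hence to $\D$. The new off-diagonal block is the rational matrix $R/b$. \fin

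Here is an example with a singularity at $0$. Take $\vi(z)=z^p$, $0<|c|<1$ and
$$A=\begin{pmatrix}c&1\\0&z/c\end{pmatrix}.$$
The degree is $0$, and the first basis vector spans a submodule of degree $\log|c|<0$. Any other submodule of rank one would give a meromorphic solution of $zy(z)=c^2y(z^p)+c$. Comparing orders at $0$ excludes a pole there. The constant terms then give $y(0)=-1/c$, whereas the terms of degree one give $y(0)=0$. So $A$ is stable, although it is triangular. Its paraunitary form $B$ is holomorphic, and $\det B$ has a single simple zero in $\D$, at $0$. By the proof of Lemma \ref{lem-potapov}, $B$ is unitarily conjugate to $\mathrm{diag}(1,z)U$ with $U\in U(2)$. The invariants $\tr A(0)=c$ and $(\det A)'(0)=1$ determine it up to conjugation:
$$B=\begin{pmatrix}c&\sqrt{1-|c|^2}\\-z\sqrt{1-|c|^2}&\bar cz\end{pmatrix}.$$

\section{Weakly admissible implies admissible over $\C$}\label{s-HP}

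Let $X=\D$ and $\vi(z)=z^p$. Fix a finite set $S\subset\D\setminus\{0\}$ such that $a^{p^n}\notin S$ for all $a\in S$ and $n\geq1$. Let $\OO_a$ be the ring of germs of holomorphic functions at $a$, and $\mathcal K_a$ its field of fractions. The following notions are the complex versions of those of \cite{Pink,GL}.

\begin{defi}
A Hodge--Pink module is a finite-dimensional complex vector space $D$ with an automorphism $\vi_D$ and an $\OO_a$-lattice $V_a\subset D\otimes\mathcal K_a$ for each $a\in S$. Morphisms are linear maps commuting with the automorphisms and sending lattices into lattices. Writing $\det V_a=(z-a)^{-m_a}\det D\otimes\OO_a$, put
$$t_H(D)=-\sum_{a\in S}m_a\log|a|,\qquad t_N(D)=-\log|\det\vi_D|.$$
A $\vi_D$-stable subspace $D'$ is given the lattices $V_a\cap(D'\otimes\mathcal K_a)$. We call $D$ weakly admissible if $t_H(D)=t_N(D)$ and $t_H(D')\leq t_N(D')$ for all such $D'$. We call it irreducible weakly admissible if moreover $D\neq0$ and the inequalities are strict for $D'\neq0,D$.
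\end{defi}

Let $A$ be a matrix as in Theorem \ref{thm-mahler}, with singularities in $S$. Put $D=\C^r$ and $\vi_D=A(0)$. The classical product
$$\xi(z)=\lim_{n\to\infty}A(z)A(z^p)\cdots A(z^{p^{n-1}})\,\vi_D^{-n}$$
converges near $0$, because successive terms differ by $O(C^n|z|^{p^n})$; compare \cite[\S2]{Poulet} and \cite[Lemma 1.2.6]{Kisin}. It satisfies $\xi(0)=1$ and $\xi(z)\vi_D=A(z)\xi(z^p)$. This equation extends $\xi$ meromorphically to $\D$. The extension is holomorphic and invertible outside the discrete set $S_\infty=\bigcup_{n\geq0}\vi^{-n}(S)$. We set $V_a=\xi^{-1}(\OO_a^r)$, and denote the resulting Hodge--Pink module by $\mathbf D(A)$.

\begin{thm}\label{thm-HP}
The map $B\mapsto\mathbf D(B)$ induces a bijection between
\begin{itemize}
\item the $U(r)$-conjugacy classes of paraunitary $r\times r$ matrices whose singularities in $\D$ lie in $S$, and
\item the isomorphism classes of $r$-dimensional direct sums of irreducible weakly admissible Hodge--Pink modules.
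\end{itemize}
\end{thm}
\pf{Proof} We first construct an inverse to $\mathbf D$. Let $D$ be a Hodge--Pink module. For $w\in S_\infty$ there is exactly one $n\geq0$ such that $a=\vi^n(w)$ lies in $S$, and we put $V_w=\vi_D^n(\vi^n)^*V_a$. Let $\mathbf M(D)$ be the bundle whose sections are the meromorphic $D$-valued functions that are holomorphic outside $S_\infty$ and lie in $V_w$ at each $w\in S_\infty$. With $\Phi=\vi_D$, it is a $\vi$-module with singularities in $S$.

For $a\in S$ we have $\vi(a)\notin S_\infty$, so $\det\Phi$ has order $m_a$ at $a$. Since $G_a(0)=-\log|a|$, we get
\begin{equation}\label{deg-HP}
\deg\mathbf M(D)=t_H(D)-t_N(D).
\end{equation}
If $D=\mathbf D(A)$, the identity $\xi(z)=A(z)\cdots A(z^{p^{n-1}})\xi(z^{p^n})\vi_D^{-n}$ shows that $\xi^{-1}(\OO_w^r)=V_w$ for all $w\in S_\infty$. So $\xi$ is a holomorphic isomorphism from $\mathbf M(D)$ to $(\OO^r,A)$. Thus every $\vi$-module with singularities in $S$ has the form $\mathbf M(D)$.

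A morphism $\mathbf M(D)\to\mathbf M(D')$ is a meromorphic matrix $F$ with $F(z)\vi_D=\vi_{D'}F(z^p)$. Its Laurent coefficients at $0$ satisfy $F_k=0$ if $p\nmid k$, and $F_{pk}\vi_D=\vi_{D'}F_k$. Hence $F$ is constant. If $F(V_a)\not\subset V'_a$ for some $a$, the morphism has a pole at every iterated preimage of $a$, which is excluded. So all morphisms between these $\vi$-modules are holomorphic, and they are exactly the morphisms of Hodge--Pink modules.

Applying this to inclusions shows that the submodules of $\mathbf M(D)$ are the $\mathbf M(D')$, for $\vi_D$-stable subspaces $D'$. By \eqref{deg-HP}, $\mathbf M(D)$ is stable of degree $0$ exactly when $D$ is irreducible weakly admissible. Theorem \ref{thm-mahler} a) and Proposition \ref{prop-nec} now show that the map in the statement is well defined and surjective.

Finally, suppose $\mathbf D(B)\simeq\mathbf D(B')$. Then $B$ and $B'$ define two canonical metrics $h,h'$ on the same $\vi$-module. The isogeny $F$ of Proposition \ref{prop-unique} and its inverse have no poles, so $F^*h$ is flat on $\D$ and equals $h'$. In the two orthonormal frames, $F$ is holomorphic and unitary. It is therefore a constant unitary matrix conjugating $B'$ to $B$. \fin

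\end{document}
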